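\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{mathrsfs}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\Tin}{T_{\rm in}}
\newcommand{\Tout}{T_{\rm out}}
\newcommand{\Rea}{\operatorname{Re}}
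\newcommand{\Ima}{\operatorname{Im}}

\title[Vortex patches with holes at every angular velocity]
{Uniformly Rotating Vortex Patches with Prescribed Holes at Every Angular
Velocity in $(0,1/2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N\ge2$. We prove that the planar Euler equation has a connected
unit-vorticity vortex patch with exactly $N$ holes, rotating with angular
velocity $\Om$, if and only if $0<\Om<1/2$. Existence was previously known
only for angular velocities in a neighborhood of $1/2$ that shrinks as $N$
grows. More generally, at each $\Om\in(0,1/2)$ every finite arrangement of
components, holes and nested islands that contains at least one hole is
realized by a rotating patch with real-analytic boundary. At each such $\Om$
there are also connected rotating patches without any symmetry, and connected
rotating patches with infinitely many holes.

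The boundary curves are added one at a time, with $\Om$ fixed throughout. A
small, nearly elliptical hole or island is inserted at an elliptic stagnation
point of the relative flow. An explicit computation shows that this creates
new elliptic stagnation points on both sides of the new curve, so the step can
be repeated. The induction starts from a branch bifurcating from concentric
circles, with a radius as the bifurcation parameter.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Rotating patches and their angular velocities}

The vorticity $\omega$ of a planar ideal fluid obeys
\begin{equation}\label{eq:euler}
 \pa_t\omega+\nabla^\perp\psi\cdot\nabla\omega=0,
 \qquad \psi=\frac1{2\pi}\log|\cdot|*\omega,
 \qquad \nabla^\perp=(-\pa_2,\pa_1).
\end{equation}
For a bounded open set $D\subset\R^2\simeq\C$ and $\Om\in\R$, put
\[
 \psi_D(x)=\frac1{2\pi}\int_D\log|x-y|\dd y,
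 \qquad
 \Psi_D(x)=\psi_D(x)-\frac\Om2|x|^2 .
\]
The set $D$ is a \emph{$V$-state} with angular velocity $\Om$ if
$\one_D(e^{-\ii\Om t}x)$ is a weak solution of \eqref{eq:euler}, that is, if
\begin{equation}\label{eq:weak}
 \int_D\nabla^\perp\Psi_D\cdot\nabla\varphi\dd x=0
 \qquad\text{for all }\varphi\in C_c^\infty(\R^2).
\end{equation}
When $D$ is bounded by finitely many disjoint $C^1$ Jordan curves,
\eqref{eq:weak} says that $\Psi_D$ is constant on each of them. The field
$\nabla^\perp\Psi_D$ is the relative velocity.

The classical examples are the Rankine disk and Kirchhoff's ellipses. Burbea
\cite{Bur82} found $m$-fold symmetric branches issuing from the disk. Their
regularity was studied in \cite{HMV13,CCG16} and their global continuation in
\cite{HMW20}. Singular points of Lipschitz $V$-states are right-angle corners
\cite{WZZ26}, and $V$-states with such corners were recently constructed in
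\cite{HTZ26}. Disconnected $V$-states arise by desingularizing point vortices;
see, for example, \cite{Gar21,HW22}. We refer to \cite{Gar26,Hmi26} for
surveys.

In the opposite direction, G\'omez-Serrano, Park, Shi and Yao
\cite[Theorem~A]{GPSY21} proved that a $V$-state with $C^1$ boundary,
connected or not, is radial up to a translation whenever
$\Om\notin(0,1/2)$. It is natural to ask whether the topology of $D$ imposes
any further restriction on $\Om$.

\subsection{Holes and the relation to earlier constructions}

A \emph{hole} of $D$ is a bounded connected component of $\R^2\setminus D$.
Nonradial $V$-states with one hole were obtained by de la Hoz, Hmidi, Mateu
and Verdera \cite{dHMV16} by bifurcation from annuli, and their bifurcation
points cover all of $(0,1/2)$. Baroncini, Cantero, Garc\'ia, Hassainia and
Mateu \cite{BCGHM26} placed several concentrated vortices inside a patch.
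Their inner components carry a large vorticity of the opposite sign, so these
solutions are not of the form $\one_D$.

The closest earlier work is that of Xue and Zhan \cite{XZ26}, who constructed
the first connected $V$-states with $N\ge2$ holes. They remove from the disk a
shrinking copy of Garc\'ia's co-rotating polygon \cite{Gar21} and correct the
result by a two-scale implicit-function argument. Their patches have dihedral
symmetry and $C^{2-\alpha}$ boundaries, and they converge to the disk. The
angular velocity is close to $1/2-\delta$, where $\delta\in(0,1/(2N))$ is the
small angular velocity of the polygon. Thus all these solutions lie in
\begin{equation}\label{eq:XZ}
 \frac12-\frac1{2N}<\Om<\frac12 .
\end{equation}
We are not aware of any construction with $N\ge2$ holes in a connected patch
outside this window.

\subsection{Main results}

Our first result replaces \eqref{eq:XZ} by the optimal range.

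\begin{theorem}\label{thm:main}
Let $N\ge2$ and $\Om\in\R$. A connected $V$-state with $C^1$ boundary, exactly
$N$ holes and angular velocity $\Om$ exists if and only if $0<\Om<1/2$.
Moreover, the following statements hold for every $\Om\in(0,1/2)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The $V$-state can be chosen with real-analytic boundary.
\item If $N\ge3$, it can in addition be chosen so that the identity is the
only isometry of $\R^2$ that preserves it.
\item There is a connected $V$-state with angular velocity $\Om$ and
infinitely many holes. It has the form
\[
 D=G\setminus\Bigl(\{x_\infty\}\cup\bigcup_{j\ge1}\overline{H_j}\Bigr),
\]
where $G$ and the $H_j$ are Jordan domains with real-analytic boundaries, and
the $\overline{H_j}$ are pairwise disjoint subsets of
$G\setminus\{x_\infty\}$ converging to the point $x_\infty\in G$.
\end{enumerate}
\end{theorem}

Connectedness plays no role in the construction. By a \emph{pattern} we mean
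the set of points that lie off a finite family of disjoint Jordan curves and
are enclosed by an odd number of them. Every bounded open set with $C^1$
boundary is a pattern. A pattern has a hole exactly when one of its curves
encloses another.

\begin{theorem}\label{thm:pattern}
Let $\Om\in(0,1/2)$, and let $U$ be a pattern with at least one hole. There is
a homeomorphism of $\R^2$ mapping $U$ onto a $V$-state $D$ with angular
velocity $\Om$. The boundary of $D$ is real-analytic, and the relative velocity
vanishes nowhere on it.
\end{theorem}

The same method applies to patterns without holes, and to holes in a patch
close to the disk, on half of the range of angular velocities.

\begin{proposition}\label{prop:half}
There is a countable set $\cK\subset(0,1/2)$ such that the following hold for
all $\mu\in(0,1/2)\setminus\cK$ and all $N\ge2$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is a $V$-state with $\Om=\mu/2$ and real-analytic boundary that
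consists of $N$ simply connected components.
\item For each $\eta>0$ there is a connected $V$-state with $\Om=(1-\mu)/2$,
real-analytic boundary and exactly $N$ holes, such that the holes lie in
$\{|x|<\eta\}$ and the outer boundary is $\eta$-close in $C^1$ to the unit
circle.
\end{enumerate}
\end{proposition}

\begin{remark}\label{rem:scope}
By Theorem~\ref{thm:pattern} and Proposition~\ref{prop:half}(i), every pattern
occurs at all but countably many $\Om\in(0,1/4)$. We do not know whether a
union of $N\ge2$ simply connected components occurs at every $\Om\in(0,1/2)$.
These are the only patterns whose set of angular velocities is left
undetermined.

Part (ii) gives convergence to the disk at all but countably many
$\Om\in(1/4,1/2)$, a range independent of $N$. Our holes have very different
sizes, so we do not recover the $N$-fold symmetry or the asymptotic expansions
of \cite{XZ26}.
\end{remark}

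\subsection{Proof strategy and the reproduction of centers}

Call a nondegenerate local extremum of $\Psi_D$ off $\pa D$ a \emph{center}.
Near a center the relative flow is almost linear, and a linear flow with closed
streamlines carries a steady elliptical patch of the required sign. These are
the elliptical vortices of Moore--Saffman \cite{MS71} and Kida \cite{Kid81}. We
glue in a small copy of the ellipse. It becomes a hole if the center lies in
$D$, and an island otherwise. As in \cite{XZ26}, the outer and inner equations
are rescaled separately and the limiting derivative is lower triangular. The
idea of growing new vortices at stagnation points of the rotating frame was
used numerically, for point vortices, by Aref and Vainchtein \cite{AV98}.

The main observation is that an insertion produces more centers than it
consumes. The flow around the ellipse has a center inside it and centers
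outside it, and the streamlines near these centers are again noncircular. Their
Hessians are explicit functions of the original Hessian, so one countable
exclusion removes the resonances of all later generations.

To start the induction at a given $\Om$, we bifurcate from $k$ concentric
circles separated by circles of stagnation points. Each stagnation circle
breaks into cat's eyes, as was shown for Burbea's branches in \cite{HMW20}, and
this supplies the first centers. No symmetry is imposed. The cokernel caused by
rotation invariance is removed by an integral identity, a device used in a
related way in \cite{HW22}.

\textbf{Organization of the paper.}
Section~\ref{sec:setting} sets up the boundary equations. The elliptical
template is analyzed in Section~\ref{sec:template}, and the initial $V$-state
is built in Section~\ref{sec:seed}. Section~\ref{sec:gluing} contains the
insertion step. The main results are proved in Section~\ref{sec:proofs}.

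\section{Boundary equations and functional setting}\label{sec:setting}

From now on $\Om\in(0,1/2)$ and $\alpha\in(0,1)$ are fixed. ``Analytic'' means
real-analytic, $\T=\R/2\pi\mathbb Z$, and $\pa=\frac12(\pa_1-\ii\pa_2)$ when
applied to functions.

\subsection{Configurations of curves}

Let $X=C^{1,\alpha}(\T;\C)$, regarded as a real Banach space. Let $X_0$ and $Y$
be the subspaces of mean-zero functions in $C^{1,\alpha}(\T;\R)$ and
$C^\alpha(\T;\R)$, so that $\pa_\theta:X_0\to Y$ is an isomorphism. Products
carry the maximum norm.

Let $\cO_k\subset X^k$ be the open set of $z=(z_1,\dots,z_k)$ such that the
$z_j$ are counterclockwise embeddings, with $z_j'\ne0$ and with pairwise
disjoint images. Write $\Gamma(z)$ for the union of the images, $E(z_j)$ for
the interior of the $j$-th curve, and $D(z)$ for the associated pattern. The
components of $\C\setminus\Gamma(z)$ are called \emph{regions}. Put
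$\sigma_j=1$ if the $j$-th curve is enclosed by an even number of the others,
and $\sigma_j=-1$ otherwise. Then
\[
 \Psi_z:=\Psi_{D(z)}=\sum_{j=1}^k\sigma_j\psi_{E(z_j)}-\frac\Om2|x|^2 ,
\]
and $D(z)$ is a $V$-state exactly when $z$ is a zero of
\[
 \cF:\cO_k\to Y^k,\qquad
 \cF_j(z)=\pa_\theta[\Psi_z(z_j)]=\nabla\Psi_z(z_j)\cdot z_j' .
\]

\begin{lemma}\label{lem:analytic}
The maps $z\mapsto\nabla\psi_{E(z_i)}\circ z_j\in C^\alpha(\T;\R^2)$, and hence
$\cF$, are analytic on $\cO_k$. The map
$(z_i,x)\mapsto\nabla\psi_{E(z_i)}(x)$ is analytic where $x\notin z_i(\T)$.
Moreover,
\begin{equation}\label{eq:lin}
 D\cF_j(z)\dot z
 =\pa_\theta\bigl[\nabla\Psi_z(z_j)\cdot\dot z_j+\dot\Psi(z_j)\bigr],
\end{equation}
where
\begin{equation}\label{eq:dotPsi}
 \dot\Psi(x)=\sum_{i=1}^k\frac{\sigma_i}{2\pi}\int_\T
 \log|x-z_i(\varphi)|\,
 \Ima\bigl(\overline{\dot z_i}\,z_i'\bigr)(\varphi)\dd\varphi
\end{equation}
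is the variation of $\Psi_z(x)$.
\end{lemma}

\begin{proof}
The Cauchy--Green formula gives, for all $x\in\C$,
\[
 4\pa\psi_{E(z_i)}(x)=-\frac1{2\pi\ii}\int_\T
 \frac{\overline{z_i(\varphi)}-\bar x}{z_i(\varphi)-x}\,
 z_i'(\varphi)\dd\varphi .
\]
This proves the second assertion. For $x=z_j(\theta)$ with $j\ne i$, the
denominator is invertible in the Banach algebra $C^\alpha(\T^2)$. For $j=i$ we
follow \cite{XZ26} and write the quotient as
\[
 -e^{-\ii(\theta+\varphi)}\frac{\overline Q}{Q},
 \qquad
 Q(\theta,\varphi)
 =\frac{z_i(\varphi)-z_i(\theta)}{e^{\ii\varphi}-e^{\ii\theta}} .
\]
Near the diagonal, $Q$ is a smooth multiple of
$\int_0^1z_i'(\theta+s(\varphi-\theta))\dd s$. Hence $z_i\mapsto Q$ is bounded
and linear from $X$ to $C^\alpha(\T^2)$, and $Q$ has no zeros for
$z\in\cO_k$. Inversion in a Banach algebra is analytic, so the first assertion
follows.

The normal displacement times the length element of the $i$-th curve is
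$\Ima(\overline{\dot z_i}z_i')\dd\varphi$. Thus \eqref{eq:dotPsi} is the
transport formula. It also holds for $x\in\Gamma(z)$, because the logarithm is
uniformly integrable along nearby curves. Since $\nabla\Psi_z(x)$ is jointly
continuous in $(z,x)$, moving the evaluation point contributes
$\nabla\Psi_z(z_j)\cdot\dot z_j$. This gives \eqref{eq:lin}.
\end{proof}

\subsection{The rotation identity and nondegeneracy}

For $z\in\cO_k$ and $f\in Y^k$, set
\[
 \ell_z(f)=\sum_{j=1}^k\sigma_j\int_\T|z_j|^2f_j\dd\theta .
\]

\begin{lemma}\label{lem:noether}
One has $\ell_z(\cF(z))=0$ for all $z\in\cO_k$. In particular, if
$\cF(z)+\lambda\xi=0$ and $\ell_z(\xi)\ne0$, then $\lambda=0$.
\end{lemma}

\begin{proof}
Write $D=D(z)$. By Stokes' theorem,
\[
 \ell_z(\cF(z))=-\int_{\pa D}\Psi_z\dd|x|^2
 =2\int_Dx^\perp\cdot\nabla\Psi_z\dd x
 =-\frac1\pi\int_D\int_D\frac{x^\perp\cdot y}{|x-y|^2}\dd y\dd x .
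\]
The last integrand is integrable and antisymmetric in $(x,y)$.
\end{proof}

We call $z\in\cO_k$ a \emph{nondegenerate solution} if $\cF(z)=0$, if
$\nabla\Psi_z\ne0$ on $\Gamma(z)$, and if there is $\xi\in Y^k$ with
$\ell_z(\xi)\ne0$ such that
\begin{equation}\label{eq:nondeg}
 X^k\times\R\ni(\dot z,\lambda)\longmapsto D\cF(z)\dot z+\lambda\xi\in Y^k
\end{equation}
has a bounded right inverse. No condition is placed on the kernel. In
particular, the enclosed areas are free to vary.

\begin{lemma}\label{lem:KNS}
If $\cF(z)=0$ and $\nabla\Psi_z\ne0$ on $\Gamma(z)$, then $\Gamma(z)$ is
analytic.
\end{lemma}

\begin{proof}
We argue as in \cite{HMW20}, using the following case of a local theorem of
Kinderlehrer, Nirenberg and Spruck \cite[Theorem~3.1$'$]{KNS78}. Suppose that
$u$ is $C^1$ across a $C^1$ arc and $C^2$ up to the arc from each side, that
$\Delta u$ is constant on each side, and that $u=0$ and $\nabla u\ne0$ on the
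arc. Then the arc is analytic.

The components of $\nabla\psi_{D(z)}$ are single-layer potentials on
$C^{1,\alpha}$ curves, whose densities are components of the normal and belong
to $C^\alpha$. Such potentials are $C^{1,\alpha}$ up to the curves from each
side. The theorem therefore applies to $\Psi_z$ minus its value on a given
curve.
\end{proof}

\subsection{Centers and their types}

A \emph{center} of $z$ is a point $x\notin\Gamma(z)$ with $\nabla\Psi_z(x)=0$
and $\det\nabla^2\Psi_z(x)>0$. Put
\[
 (\sigma,\mu)=
 \begin{cases}(1,\,1-2\Om),&x\in D(z),\\(-1,\,2\Om),&x\notin D(z).\end{cases}
\]
Since $\Delta\Psi_z=\one_{D(z)}-2\Om$, the matrix $\sigma\nabla^2\Psi_z(x)$ is
positive definite with trace $\mu\in(0,1)$. We write its eigenvalues as
$(\mu\pm\gamma)/2$, where $0\le\gamma<\mu$, and call $(\mu,\gamma)$ the
\emph{type} of the center. Thus
\begin{equation}\label{eq:gamma}
 \gamma^2=\mu^2-4\det\nabla^2\Psi_z(x),
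\end{equation}
and $\gamma$ is an analytic function of the Hessian as long as $\gamma>0$. Let
\[
 \cT=\{(\mu,\gamma):0<\gamma<\mu<1\}.
\]

\section{The elliptical template and its centers}\label{sec:template}

\subsection{The steady ellipse}

Let $(\mu,\gamma)\in\cT$, or let $\gamma=0$ and $0<\mu<1/2$. The inner problem
at a center of this type is $\cG(p)=0$, where $p\in\cO_1$ and
\[
 \cG(p)=\pa_\theta\bigl[H(p)-\psi_{E(p)}(p)\bigr],
 \qquad
 H(y)=\frac14\bigl(\mu|y|^2-\gamma\Rea y^2\bigr).
\]
Define $q\in(0,1)$ and $\kappa>0$ by
\begin{equation}\label{eq:q}
 \kappa=\frac{1-\mu}{1+q^2},\qquad \gamma=q(1-2\kappa).
\end{equation}
These equations have exactly one solution. Indeed, $1-2\kappa$ is strictly
increasing in $q>0$ and is positive exactly for
$q>q_0:=\max\{0,1-2\mu\}^{1/2}$. On $(q_0,1)$ the function $q(1-2\kappa)$ has
positive derivative and increases from $0$ to $\mu$. Hence $q$ is analytic on
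$\cT$ and strictly increasing in $\gamma$. If $\gamma=0$, then
$q=\sqrt{1-2\mu}$ and $\kappa=1/2$; this case is Kirchhoff's ellipse. Put
\[
 p_0(\theta)=e^{\ii\theta}+qe^{-\ii\theta},\qquad E=E(p_0),\qquad
 \Phi=H-\psi_E .
\]

Part (i) of the next lemma is classical \cite{MS71,Kid81}. Parts (ii) and
(iii) drive the induction.

\begin{lemma}\label{lem:ellipse}
The following properties hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item One has $\cG(p_0)=0$, and $\nabla\Phi\ne0$ on $\pa E$.
\item The point $y_{\rm in}=0\in E$ is a critical point of $\Phi$. The
eigenvalues of $-\nabla^2\Phi(y_{\rm in})$ are $(1-\mu\pm\gamma_{\rm in})/2$,
where
\[
 \gamma_{\rm in}=(1-\mu)\frac{2q}{1+q^2}\in(0,1-\mu).
\]
\item There is a critical point $y_{\rm out}\notin\overline E$ of $\Phi$. The
eigenvalues of $\nabla^2\Phi(y_{\rm out})$ are $(\mu\pm\gamma_{\rm out})/2$,
where
\begin{equation}\label{eq:gout}
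 \gamma_{\rm out}=\mu-\frac{2q\kappa^2(1-q)^2}{1-2q\kappa}\in(\gamma,\mu).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Parametrize the exterior of $E$ by $y=w+q/w$, $|w|>1$. Then
\[
 4\pa\psi_E=\bar y-qy\quad\text{in }E,
 \qquad
 4\pa\psi_E=\frac{1-q^2}{w}\quad\text{outside }E .
\]
Indeed, the right-hand sides agree on $\pa E$, and they define a function that
vanishes at infinity and has $\bar\pa$-derivative $\one_E$. By \eqref{eq:q},
\begin{equation}\label{eq:inside}
 \Phi(y)-\Phi(0)=-\frac14\bigl((1-\mu)|y|^2-2q\kappa\Rea y^2\bigr)
 =-\frac\kappa4|y-q\bar y|^2
 \qquad\text{in }\overline E .
\end{equation}
Since $p_0-q\overline{p_0}=(1-q^2)e^{\ii\theta}$, this proves (i) and (ii).

Outside $E$ we have
\[
 4\pa\Phi=\mu\bar y-\gamma y-\frac{1-q^2}w,
 \qquad
 4\pa^2\Phi=-\gamma+\frac{1-q^2}{w^2-q},
 \qquad \Delta\Phi=\mu .
\]
Also, \eqref{eq:q} gives
\begin{equation}\label{eq:mupm}
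 \mu\pm\gamma=(1\pm q)\bigl(1-\kappa(1\pm q)\bigr).
\end{equation}
At $w=\ii s$ with $s>0$, the equation $\pa\Phi=0$ reads
\[
 s^2=q+\frac{1-q^2}{\mu+\gamma}.
\]
Its root satisfies $s>1$, because $0<\mu+\gamma<1+q$. It therefore defines a
critical point $y_{\rm out}=\ii(s-q/s)\notin\overline E$. The Hessian there has
eigenvalues $(\mu\pm\gamma_{\rm out})/2$, with
\[
 \gamma_{\rm out}=|4\pa^2\Phi|=\gamma+\frac{1-q^2}{s^2+q}>\gamma .
\]
By \eqref{eq:mupm},
\[
 s^2+q=\frac{(1+q)(1-2q\kappa)}{1-\kappa(1+q)},
\]
and consequently
\[
 \mu-\gamma_{\rm out}
 =(1-q)\left[1-\kappa(1-q)-\frac{1-\kappa(1+q)}{1-2q\kappa}\right]
 =\frac{2q\kappa^2(1-q)^2}{1-2q\kappa}.
\]
This is positive, since $2q\kappa=\gamma_{\rm in}<1$.
\end{proof}

We thus obtain two analytic maps of $\cT$ into itself,
\[
 \Tin(\mu,\gamma)=(1-\mu,\gamma_{\rm in}),
 \qquad
 \Tout(\mu,\gamma)=(\mu,\gamma_{\rm out}).
\]
They are also defined, with values in $\cT$, at the points $(\mu,0)$ with
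$0<\mu<1/2$.

\subsection{The linearized operator}

For $n\ge1$, set
\begin{equation}\label{eq:eig}
 \Lambda_n^\pm(\mu,\gamma)=\frac{1\pm q^n}{n}-\kappa(1-q^2).
\end{equation}
For $\gamma=0$ these are the familiar multipliers of Kirchhoff's ellipse
\cite{Lov93,HM16}, and $\Lambda_2^-=0$. A type in $\cT$ is \emph{nonresonant}
if none of the numbers \eqref{eq:eig} vanishes.

\begin{lemma}\label{lem:linellipse}
If $(\mu,\gamma)\in\cT$ is nonresonant, then $D\cG(p_0):X\to Y$ has a bounded
right inverse. If $\gamma=0$ and $\Lambda_2^-$ is the only vanishing number in
\eqref{eq:eig}, then the same is true of
$(\dot p,\lambda)\mapsto D\cG(p_0)\dot p+\lambda\cos2\theta$.
\end{lemma}

\begin{proof}
For $g\in X_0$ take $\dot p=-\ii gp_0'/|p_0'|^2$, so that
$\Ima(\overline{\dot p}\,p_0')=g$. By \eqref{eq:inside},
\[
 \nabla\Phi(p_0)\cdot\dot p
 =-\frac\kappa2(1-q^2)
 \Rea\bigl(\overline{\dot p}\,(e^{\ii\theta}-qe^{-\ii\theta})\bigr)
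 =-\frac\kappa2(1-q^2)g .
\]
The computation leading to \eqref{eq:lin} now gives
$D\cG(p_0)\dot p=\frac12\pa_\theta\Lambda g$, where
\[
 \Lambda g=-\kappa(1-q^2)g
 -\frac1\pi\int_\T\log|p_0(\cdot)-p_0(\varphi)|\,g(\varphi)\dd\varphi .
\]
The factorization
$p_0(\theta)-p_0(\varphi)
=(e^{\ii\theta}-e^{\ii\varphi})(1-qe^{-\ii(\theta+\varphi)})$ yields
\[
 \log|p_0(\theta)-p_0(\varphi)|
 =-\sum_{n\ge1}\frac{\cos n(\theta-\varphi)+q^n\cos n(\theta+\varphi)}n .
\]
Hence $\Lambda$ multiplies the coefficient of $\cos n\theta$ by $\Lambda_n^+$
and that of $\sin n\theta$ by $\Lambda_n^-$.

Convolution with an integrable function is compact on $X_0$, being a norm limit
of convolutions with trigonometric polynomials. The remaining part of the kernel
is smooth. Thus $\Lambda$ is Fredholm of index zero on $X_0$. In the first case
it is injective, hence invertible. In the second case its kernel is spanned by
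$\sin2\theta$, and $\pa_\theta\Lambda$ maps the functions in $X_0$ orthogonal
to $\sin2\theta$ isomorphically onto those in $Y$ orthogonal to $\cos2\theta$.
\end{proof}

\subsection{Exclusion of resonances}

A type $\tau\in\cT$ is \emph{admissible} if $\tau$ and its images under all
finite compositions of $\Tin$ and $\Tout$ are nonresonant. It is \emph{weakly
admissible} if $\Tout^j\tau$ is nonresonant for all $j\ge0$. Both maps preserve
admissibility, and $\Tout$ preserves weak admissibility. A center is called
(weakly) admissible when its type is.

\begin{lemma}\label{lem:countable}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item For each $\mu\in(0,1)$, the type $(\mu,\gamma)$ is admissible for all but
countably many $\gamma\in(0,\mu)$.
\item There is a countable set $\cK\subset(0,1/2)$ such that, for
$\mu\in(0,1/2)\setminus\cK$, the number $1/\mu$ is not an integer,
$\Lambda_2^-$ is the only vanishing number among the $\Lambda_n^\pm(\mu,0)$,
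and $\Tout(\mu,0)$ is weakly admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For fixed $\mu$, the function $(1+q^2)\Lambda_n^\pm$ is a polynomial in $q$
of degree $n+2$. Hence only countably many $\gamma$ are resonant. The map
$\gamma\mapsto\gamma_{\rm in}$ is injective. The map
$\gamma\mapsto\gamma_{\rm out}$ is analytic on $(0,\mu)$, and it is not
constant because $\gamma<\gamma_{\rm out}<\mu$. Therefore every finite
composition of $\Tin$ and $\Tout$ has countable fibers. There are countably
many compositions, and (i) follows.

(ii) With $q=\sqrt{1-2\mu}$ we have
$\Lambda_n^\pm(\mu,0)=(1\pm q^n)/n-(1-q^2)/2$. This polynomial in $q$ vanishes
identically only in the case of $\Lambda_2^-$.

For $j\ge1$ write $\Tout^j(\mu,0)=(\mu,\gamma_j)$, and let $q_j,\kappa_j$ be
the corresponding solution of \eqref{eq:q}. These are analytic functions of
$\mu\in(0,1/2)$. By \eqref{eq:gout},
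\[
 \mu>\gamma_j\ge\gamma_1=\frac{1-\sqrt{1-2\mu}}2 ,
\]
so $\gamma_j\to1/2$ as $\mu\uparrow1/2$. By \eqref{eq:q}, every limit point
$q_*$ of $q_j$ satisfies $q_*^3/(1+q_*^2)=1/2$. Hence $q_j\to1$ and
$\kappa_j\to1/4$, and
\[
 \Lambda_n^+(\mu,\gamma_j)\longrightarrow\frac2n,
 \qquad
 \frac{\Lambda_n^-(\mu,\gamma_j)}{1-q_j}\longrightarrow\frac12 .
\]
Thus none of the analytic functions $\mu\mapsto\Lambda_n^\pm(\mu,\gamma_j)$
vanishes identically. Let $\cK$ consist of their zeros, the zeros of the
functions $\Lambda_n^\pm(\mu,0)$ other than $\Lambda_2^-$, and the numbers
$1/n$ with $n\ge3$.
\end{proof}

\section{A nested seed with prescribed angular velocity}\label{sec:seed}

This section provides the starting point of the induction.

\begin{proposition}\label{prop:seed}
For every $\Om\in(0,1/2)$ and every $k\ge2$ there is a nondegenerate solution
$z\in\cO_k$ with $E(z_1)\Subset\dots\Subset E(z_k)$ such that every region
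other than $E(z_1)$ contains an admissible center. For $k=2$ one may also
require that $D(z)$ contain two admissible centers that are not collinear with
the centroid of $E(z_1)$.
\end{proposition}

For $k=2$ the underlying bifurcation is that of \cite{dHMV16}. Here we keep
$\Om$ fixed, and we must control all Fourier modes, not only the multiples of
the bifurcating one.

\subsection{Concentric circles and their dispersion relation}

Consider $k\ge1$ circles of radii $1=r_1<\dots<r_k$ about the origin, so that
$\sigma_j=(-1)^{k-j}$. We use this formula also for $j=0$. Let
$A_0,\dots,A_k$ be the regions, listed from the inside out, and let
$\Psi^0(r)$ be the relative stream function. In $A_j$ one has
$\Delta\Psi^0=-\sigma_j\mu_j$, where $\mu_j=2\Om$ if $k-j$ is even and
$\mu_j=1-2\Om$ otherwise. Note that $\mu_{j-1}+\mu_j=1$.

Put $c_0=0$. We choose the radii successively subject to $r_j>c_{j-1}$, and
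define $d_j>0$ and $c_j>r_j$ by
\begin{equation}\label{eq:dc}
 d_jr_j^2=\mu_{j-1}(r_j^2-c_{j-1}^2)=\mu_j(c_j^2-r_j^2).
\end{equation}
Integration of the radial equation gives
\begin{equation}\label{eq:radial}
 2r\,\pa_r\Psi^0=\sigma_j\mu_j(c_j^2-r^2)\quad\text{in }A_j,
 \qquad
 2\pa_r\Psi^0(r_j)=\sigma_jd_jr_j\ne0 .
\end{equation}
Each $A_j$ with $j\ge1$ thus contains the stagnation circle $|x|=c_j$.

We perturb the circles by means of the chart
\begin{equation}\label{eq:chart}
 z_j(\theta)=\bigl(r_j^2+2\sigma_jg_j(\theta)\bigr)^{1/2}e^{\ii\theta},
 \qquad g\in X_0^k .
\end{equation}
Let $L:X_0^k\to Y^k$ be the derivative of $\cF$ in this chart at $g=0$, and put
$\rho(r,s)=\min\{r/s,s/r\}$. For $g=v\cos n\theta$ with $v\in\R^k$, formulas
\eqref{eq:lin}, \eqref{eq:dotPsi} and \eqref{eq:radial} give
\begin{equation}\label{eq:L}
 \dot\Psi(re^{\ii\theta})
 =-\frac1{2n}\sum_{j=1}^k\rho(r,r_j)^nv_j\cos n\theta,
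 \qquad
 Lg=\frac12\pa_\theta(M_nv\cos n\theta),
\end{equation}
where $M_n$ is the symmetric matrix
\[
 (M_n)_{ij}=d_i\delta_{ij}-\frac1n\rho(r_i,r_j)^n .
\]
The same formulas hold with sines. As in Lemma~\ref{lem:linellipse}, $L$ is a
compact perturbation of an isomorphism, so it is Fredholm of index zero.

To compute $\det M_n$, define $U_n:(0,\infty)\to\R$ and $v^{(n)}\in\R^k$
recursively by
\begin{equation}\label{eq:U}
 U_n(r)=r^n-\frac1n\sum_{j:\,r_j<r}v_j^{(n)}
 \left[\Bigl(\frac r{r_j}\Bigr)^n-\Bigl(\frac{r_j}r\Bigr)^n\right],
 \qquad v_j^{(n)}=\frac{U_n(r_j)}{d_j}.
\end{equation}
For $r>r_k$ the coefficient of $r^n$ in $U_n$ is
\[
 a_n=1-\frac1n\sum_{j=1}^kv_j^{(n)}r_j^{-n}.
\]
The identity
$\rho(r,s)^n=(r/s)^n-\one_{\{s<r\}}[(r/s)^n-(s/r)^n]$ shows that
\begin{equation}\label{eq:Uid}
 \frac1n\sum_{j=1}^k\rho(r,r_j)^nv_j^{(n)}=U_n(r)-a_nr^n,
 \qquad
 M_nv^{(n)}=a_n(r_i^n)_{i}.
\end{equation}
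It also shows that $M_n=S_n-\frac1n(r_i^nr_j^{-n})_{i,j}$, where $S_n$ is lower
triangular with diagonal $(d_i)$ and $S_nv^{(n)}=(r_i^n)_i$. The determinant
formula for a rank-one perturbation gives
\begin{equation}\label{eq:det}
 \det M_n=d_1\cdots d_k\,a_n .
\end{equation}

\begin{lemma}\label{lem:radii}
Let $k\ge2$. The radii and an integer $m\ge3$ can be chosen so that
\[
 a_m=0,\qquad \frac{\pa a_m}{\pa r_k}\ne0,\qquad
 a_n\ne0\ \ (n\ne m),\qquad U_m>0\ \text{ on }(0,\infty).
\]
\end{lemma}

\begin{proof}
\noindent\emph{Step 1. The first mode.}
The function $\Delta\Psi^0$ jumps by $-\sigma_j$ across $r=r_j$. Hence
\[
 2\pa_r\Psi^0(r)=\sigma_1\mu_0r
 -\sum_{j:\,r_j<r}\sigma_jr_j\Bigl(\frac r{r_j}-\frac{r_j}r\Bigr).
\]
Since $\sigma_jr_j=2\pa_r\Psi^0(r_j)/d_j$, comparison with \eqref{eq:U} gives
$2\pa_r\Psi^0=\sigma_1\mu_0U_1$. Letting $r\to\infty$, we find
$a_1=-2\Om\sigma_1/\mu_0\ne0$ for every choice of the radii.

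\medskip
\noindent\emph{Step 2. The inner radii.}
We choose $r_2,\dots,r_{k-1}$ so that
\begin{equation}\label{eq:Uc}
 U_n(c_j)\ne0\qquad\text{for all }n\ge2,\ 1\le j\le k-1 .
\end{equation}
The number $U_n(c_j)$ depends only on $r_1,\dots,r_j$. For $j=1$ we have
$d_1=\mu_0=1-\mu_1$ and $c_1^{-2}=\mu_1$, so
\[
 U_n(c_1)=c_1^n\Bigl(1-\frac{1+\mu_1+\dots+\mu_1^{n-1}}n\Bigr)>0
 \qquad(n\ge2).
\]
Suppose that $r_1,\dots,r_{j-1}$ have been chosen. Then $U_n(c_j)$ is an
analytic function of $r_j\in(c_{j-1},\infty)$. As $r_j\downarrow c_{j-1}$ we
have $d_j\to0$, while $(c_j/r_j)^2=1+d_j/\mu_j$. Therefore
\[
 \frac{(c_j/r_j)^n-(r_j/c_j)^n}{nd_j}\longrightarrow\frac1{\mu_j},
 \qquad
 U_n(c_j)\longrightarrow\Bigl(1-\frac1{\mu_j}\Bigr)U_n(c_{j-1})\ne0 .
\]
Thus only countably many values of $r_j$ violate \eqref{eq:Uc}, and we take any
other value.

\medskip
\noindent\emph{Step 3. The outer radius.}
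Write $c=c_{k-1}$ and $R=r_k>c$, so that $d_k=d(R):=\mu_{k-1}(1-c^2/R^2)$. The
constants below are independent of $n$ and $R$. Induction over
$r_1,\dots,r_{k-1}$ in \eqref{eq:U} gives
\begin{equation}\label{eq:Ularge}
 |r^{-n}U_n(r)-1|\le C/n\qquad(0<r\le R).
\end{equation}
On $[r_{k-1},R]$ we have $U_n=P_nr^n+Q_nr^{-n}$. The coefficients do not depend
on $R$, and they satisfy $|P_n-1|\le C/n$ and $|Q_n|\le Cr_{k-1}^{2n}$.
Moreover,
\begin{equation}\label{eq:an1}
 d(R)\,a_n=P_nd(R)-\frac1nR^{-n}U_n(R).
\end{equation}
For large $n$ this can be written as
\begin{equation}\label{eq:an2}
 d(R)\,a_n=P_n\Bigl(d(R)-\frac1n-b_n(R)\Bigr),
 \qquad b_n(R)=\frac{Q_nR^{-2n}}{nP_n},
\end{equation}
and $|b_n|+|b_n'|\le C(r_{k-1}/c)^{2n}$ on $[c,\infty)$. Since $r_{k-1}<c$, we
can fix $n_0\ge3$ such that $P_n\ge1/2$ and $|b_n|<1/(2n(n+1))$ for all
$n\ge n_0$. For these $n$, the equation $a_n=0$ forces
\[
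 \Bigl|d(R)-\frac1n\Bigr|<\frac1{2n(n+1)} .
\]
The intervals so defined are pairwise disjoint. Hence, for each $R$, at most one
$a_n$ with $n\ge n_0$ vanishes.

For large $m$, \eqref{eq:an2} and the intermediate value theorem give a zero
$R_m$ of $a_m$ with $0<d(R_m)<2/m$. Then $R_m\to c$ as $m\to\infty$. The zero is
simple for large $m$, because $d'(c)>0$ and $b_m'\to0$ uniformly. For each of
the finitely many $n$ with $2\le n<n_0$, the right-hand side of \eqref{eq:an1}
at $R=R_m$ tends to $-c^{-n}U_n(c)/n$, which is nonzero by \eqref{eq:Uc}.

Finally, $U_m>0$ on $(0,R_m]$ for large $m$ by \eqref{eq:Ularge}. For $r>R_m$
we have $U_m(r)=U_m(R_m)(R_m/r)^m>0$, since $a_m=0$. It remains to take
$r_k=R_m$ with $m$ large.
\end{proof}

\subsection{Bifurcation and the first centers}

\begin{proof}[Proof of Proposition~\ref{prop:seed}]
\noindent\emph{Step 1. The branch.}
Take the radii from Lemma~\ref{lem:radii} and put $v=v^{(m)}\ne0$. By
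\eqref{eq:det}, $M_n$ is invertible for $n\ne m$, and $\det M_m$ has a simple
zero as a function of $r_k$. Hence $M_m$ has rank $k-1$. By \eqref{eq:Uid} its
kernel is spanned by $v$, so its adjugate is a nonzero multiple of $vv^T$.
Jacobi's formula then gives
\begin{equation}\label{eq:trans}
 v\cdot M_m'v\ne0,\qquad M_m':=\pa M_m/\pa r_k .
\end{equation}
The kernel of $L$ is spanned by $\xi:=v\cos m\theta$ and $v\sin m\theta$. The
range of $L$ is $L^2$-orthogonal to these two functions. Since the index is
zero, it equals their orthogonal complement in $Y^k$. Let $W$ be their
orthogonal complement in $X_0^k$.

We use the rescaling of Crandall and Rabinowitz \cite{CR71}, with one extra
multiplier. Denote by $z[R,g]$ the chart \eqref{eq:chart} with $r_k=R$. For
$g\in W$, set
\[
 \mathscr S(t,R,g,\lambda)=t^{-1}\cF\bigl(z[R,t(\xi+g)]\bigr)+\lambda\xi .
\]
Since $\cF(z[R,0])=0$, this map extends analytically to $t=0$. It vanishes at
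$(0,R_m,0,0)$, where its derivative in $(R,g,\lambda)$ is
\[
 (\dot R,\dot g,\dot\lambda)\longmapsto
 L\dot g-\frac m2\dot R\,M_m'v\sin m\theta+\dot\lambda\,v\cos m\theta .
\]
By \eqref{eq:trans} this is an isomorphism from $\R\times W\times\R$ onto
$Y^k$. We obtain an analytic branch $(R(t),g(t),\lambda(t))$ of zeros. For
$z(t)=z[R(t),t(\xi+g(t))]$ one has
\[
 \ell_{z(t)}(\xi)=2t\int_\T(\xi+g(t))\cdot\xi\dd\theta=2\pi t|v|^2 .
\]
Lemma~\ref{lem:noether} gives $\lambda(t)=0$ and $\cF(z(t))=0$ for small
$t\ne0$. The derivative of $\mathscr S$ remains invertible along the branch.
For $t\ne0$ it factors through \eqref{eq:nondeg}, which therefore has a bounded
right inverse. By \eqref{eq:radial} and continuity, $\nabla\Psi_{z(t)}\ne0$ on
the curves. Thus $z(t)$ is nondegenerate for small $t\ne0$.

\medskip
\noindent\emph{Step 2. The centers.}
Fix $1\le j\le k$, write $\Psi=\Psi_{z(t)}$, and use polar coordinates near the
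circle $r=c_j$. The pair $(\pa_r\Psi,\,t^{-1}\pa_\theta\Psi)$ is analytic in
$(t,r,\theta)$. The variation of $R$ contributes only a radial function to
$\dot\Psi$. Hence, by \eqref{eq:L} and \eqref{eq:Uid}, the value of the pair at
$t=0$ is
\[
 \Bigl(\pa_r\Psi^0(r),\ \frac m2U_m(r)\sin m\theta\Bigr).
\]
Since $\pa_r^2\Psi^0(c_j)=-\sigma_j\mu_j$ and $U_m(c_j)>0$, the zeros
$(c_j,l\pi/m)$, $l\in\mathbb Z$, are nondegenerate. They continue analytically
to critical points of $\Psi$, at which
\[
 \det\nabla^2\Psi
 =\frac{\pa_r^2\Psi\,\pa_\theta^2\Psi-(\pa_r\pa_\theta\Psi)^2}{r^2}
 =-\sigma_j(-1)^l\,\frac{\mu_jm^2U_m(c_j)}{2c_j^2}\,t+O(t^2).
\]
For small $t>0$, the $m$ points with $(-1)^l=-\sigma_j$ are therefore centers.
By \eqref{eq:gamma}, each has a type $(\mu_j,\gamma(t))$, where $\gamma$ is
analytic, $\gamma(0)=\mu_j$ and $\gamma'(0)<0$. Lemma~\ref{lem:countable}(i)
shows that all these centers, for all $j$, are admissible for every small $t>0$
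outside a countable set.

If $k=2$, two of the centers in $D(z(t))$ tend to $c_1$ and
$c_1e^{2\pi\ii/m}$ as $t\to0$, while the centroid of the hole tends to $0$.
These three points are not collinear, because $m\ge3$.
\end{proof}

\section{The coupled implicit-function argument}\label{sec:gluing}

We now insert the template at a center.

\begin{proposition}[Insertion]\label{prop:insert}
Let $x_0$ be a center of type $\tau=(\mu,\gamma)$ of $z^0\in\cO_k$. Assume that
either
\begin{enumerate}[label=\textup{(\alph*)}]
\item $z^0$ is a nondegenerate solution and $\tau\in\cT$ is nonresonant, or
\item $k=1$, $z^0(\theta)=e^{\ii\theta}$, $x_0=0$, and
$\mu=1-2\Om\in(0,1/2)\setminus\cK$.
\end{enumerate}
Then there are $z(\eps)\in\cO_k$, $x(\eps)\in\C$ and $p(\eps)\in\cO_1$, analytic
near $\eps=0$ with $z(0)=z^0$ and $x(0)=x_0$, such that the following hold for
small $\eps>0$.
\begin{enumerate}[label=\textup{(\roman*)}]
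\item The configuration $\widehat z(\eps)=(z(\eps),\,x(\eps)+\eps p(\eps))$ is
a nondegenerate solution in $\cO_{k+1}$, with the same angular velocity.
\item It has two centers at distance $O(\eps)$ from $x_0$, one inside and one
outside the new curve. Their types tend to $\Tin\tau$ and $\Tout\tau$,
respectively. Any finitely many given centers of $z^0$, different from $x_0$
and with types in $\cT$, continue to centers of $\widehat z(\eps)$, whose
positions and types tend to the original ones.
\item For all but countably many $\eps$, each center in \textup{(ii)} is
admissible if its limiting type is admissible, and weakly admissible if its
limiting type is weakly admissible.
\end{enumerate}
\end{proposition}

\begin{proof}
\noindent\emph{Step 1. The renormalized equations.}
Let $\sigma$ be the sign attached to $x_0$. After a rotation about the origin
we may assume that $\sigma\nabla^2\Psi_{z^0}(x_0)=\nabla^2H$. For $z$ near
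$z^0$, the function $\Psi_z$ has a unique critical point $\chi(z)$ near $x_0$,
and $\chi$ is analytic. We attach the new curve to this moving point:
\[
 \widehat z=(z,\ \chi(z)+\eps p),\qquad p\text{ near }p_0 .
\]
For small $\eps>0$ the new curve is disjoint from the old ones and encloses none
of them. The old signs are unchanged, $\sigma_{k+1}=-\sigma$, and
\[
 \Psi_{\widehat z}=\Psi_z-\sigma\psi_{\chi(z)+\eps E(p)} .
\]
For $x$ away from $x_0$, the Cauchy--Green formula gives
\begin{equation}\label{eq:far}
 4\pa\psi_{\chi(z)+\eps E(p)}(x)
 =\frac{\eps^2}{2\pi\ii}\int_\T\frac{\bar p\,p'}{x-\chi(z)-\eps p}\dd\theta .
\end{equation}
Hence the outer residual
$\mathscr F_{\rm o}(\eps,z,p):=(\cF_j(\widehat z))_{j\le k}$ extends
analytically to a neighborhood of $(0,z^0,p_0)$, with
$\mathscr F_{\rm o}(0,z,p)=\cF(z)$.

On the inner scale, the identity
$\nabla\psi_{\eps E(p)}(\eps y)=\eps\nabla\psi_{E(p)}(y)$ gives
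\begin{equation}\label{eq:near}
 \frac\sigma\eps\nabla\Psi_{\widehat z}(\chi(z)+\eps y)
 =V(\eps,z,y)-\nabla\psi_{E(p)}(y),
\end{equation}
where $V(\eps,z,y)=\sigma\eps^{-1}\nabla\Psi_z(\chi(z)+\eps y)$. The map
$(z,y)\mapsto\sigma\nabla\Psi_z(\chi(z)+y)$ is analytic near $(z^0,0)$ and
vanishes at $y=0$. Expanding it in the two real coordinates of $y$, we obtain
\[
 V(\eps,z,y)=\sum_{|\beta|\ge1}\eps^{|\beta|-1}V_\beta(z)y^\beta,
 \qquad
 V(0,z,y)=\sigma\nabla^2\Psi_z(\chi(z))y .
\]
The coefficients satisfy $|V_\beta|\le C^{|\beta|}$ on a fixed complex
neighborhood of $z^0$. For small $\eps$ the series thus defines an analytic map
for bounded $y$, and also when $y$ is replaced by $p$ in the Banach algebra
$C^\alpha(\T)$. Together with Lemma~\ref{lem:analytic}, this shows that the
inner residual
\[
 \mathscr F_{\rm i}(\eps,z,p):=\frac\sigma{\eps^2}\cF_{k+1}(\widehat z)
 =\bigl(V(\eps,z,p)-\nabla\psi_{E(p)}(p)\bigr)\cdot p'
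\]
extends analytically to a neighborhood of $(0,z^0,p_0)$, with
$\mathscr F_{\rm i}(0,z^0,p)=\cG(p)$. Both extensions have mean zero, by
analytic continuation from $\eps>0$.

\medskip
\noindent\emph{Step 2. Solution of the coupled system.}
The map $\mathscr F=(\mathscr F_{\rm o},\mathscr F_{\rm i})$ vanishes at
$(0,z^0,p_0)$, and
\[
 D_{(z,p)}\mathscr F(0,z^0,p_0)
 =\begin{pmatrix}D\cF(z^0)&0\\ *&D\cG(p_0)\end{pmatrix}.
\]
In case (a) let $\Xi=(\xi,0)$, with $\xi$ as in \eqref{eq:nondeg}. In case (b)
let $\Xi=(0,\cos2\theta)$. In the latter case $\gamma=0$, and $D\cF(z^0)$ has a
bounded right inverse, because \eqref{eq:L} holds with $M_n=\mu-1/n\ne0$.

By Lemmas~\ref{lem:linellipse} and~\ref{lem:countable}(ii), in both cases one
diagonal block is right-invertible, and the other becomes so when the multiplier
is added. Hence the derivative of $\mathscr F+\lambda\Xi$ in $(z,p,\lambda)$
has a bounded right inverse. Lemma~\ref{lem:IFT} gives an analytic branch
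$(z(\eps),p(\eps),\lambda(\eps))$ of zeros through $(z^0,p_0,0)$, along which
this derivative remains right-invertible. Put $x(\eps)=\chi(z(\eps))$.

We claim that $\ell_{\widehat z(\eps)}(\Xi)\ne0$ for small $\eps>0$. In case
(a) this quantity tends to $\ell_{z^0}(\xi)\ne0$. In case (b) we have $x(0)=0$,
so
\[
 \eps^{-2}\ell_{\widehat z(\eps)}(\Xi)\longrightarrow
 -\int_\T|x'(0)+p_0|^2\cos2\theta\dd\theta=-2\pi q\ne0 .
\]
Since $\cF(\widehat z(\eps))$ equals $\lambda(\eps)\Xi$ times a nonzero number,
Lemma~\ref{lem:noether} gives $\lambda(\eps)=0$. Thus
$\cF(\widehat z(\eps))=0$.

For fixed $\eps>0$, the map $(z,p)\mapsto\widehat z$ is a local diffeomorphism,
and $\mathscr F$ differs from $\cF(\widehat z)$ only by a nonzero factor in the
last component. Therefore \eqref{eq:nondeg} is right-invertible at
$\widehat z(\eps)$, with $\Xi$ in place of $\xi$. The gradient of
$\Psi_{\widehat z(\eps)}$ is nonzero on the old curves by continuity. On the new
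curve, the right-hand side of \eqref{eq:near} converges uniformly to
$\nabla\Phi(p_0)$, which has no zeros. This proves (i).

\medskip
\noindent\emph{Step 3. The centers.}
Along the branch, the right-hand side of \eqref{eq:near} is analytic in
$(\eps,y)$ near $(0,y_{\rm in})$ and $(0,y_{\rm out})$. It equals
$\nabla\Phi(y)$ at $\eps=0$, and for $\eps>0$ its $y$-derivative is
$\sigma\nabla^2\Psi_{\widehat z(\eps)}(x(\eps)+\eps y)$. By
Lemma~\ref{lem:ellipse} and the implicit-function theorem, $y_{\rm in}$ and
$y_{\rm out}$ continue to centers. Their signs are $-\sigma$ and $\sigma$, so
their types tend to $\Tin\tau$ and $\Tout\tau$. By \eqref{eq:far}, the same
argument applies in the unscaled variable to the given centers of $z^0$. This
proves (ii).

For each of these finitely many centers, the first entry of the type does not
depend on $\eps$. By \eqref{eq:gamma}, the second entry extends to an analytic
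function on an interval around $\eps=0$. If this function is constant, the type
equals its limit. Otherwise it has countable fibers, and
Lemma~\ref{lem:countable}(i) shows that the type is admissible for all but
countably many $\eps$. This proves (iii).
\end{proof}

\section{Topology and geometry of the solutions}\label{sec:proofs}

In this section, \emph{inserting a curve} means applying
Proposition~\ref{prop:insert} with a small $\eps$ for which (iii) holds. Such
$\eps$ can be taken as small as we please. Each is fixed before the next one is
chosen, so no uniform estimates are needed.

\begin{proof}[Proof of Theorem~\ref{thm:pattern}]
Order the curves of $U$ by enclosure. By repeated use of the Schoenflies
theorem, two finite families of disjoint Jordan curves with isomorphic orders
are related by a homeomorphism of the plane, and this homeomorphism matches
their patterns. By Lemma~\ref{lem:KNS}, it therefore suffices to realize the
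order by a nondegenerate solution.

Since $U$ has a hole, the order contains a maximal chain of length $k\ge2$.
Realize this chain by Proposition~\ref{prop:seed}. Then
\begin{equation}\label{eq:invariant}
 \text{every region other than $E(z_1)$ contains an admissible center.}
\end{equation}
List the remaining curves so that each comes after all the remaining curves
that enclose it. None of them encloses a curve of the chain, and none is
enclosed by the innermost curve of the chain, since otherwise the chain would
not be maximal. When its turn comes, each curve must therefore be placed in a
specified region other than $E(z_1)$, without enclosing any curve already
present.

Insert it at an admissible center of that region. By
Proposition~\ref{prop:insert}, the new solution is nondegenerate and has
admissible centers on both sides of the new curve. The admissible centers
selected in the other regions persist. Thus \eqref{eq:invariant} is preserved,
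and the process ends after finitely many steps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A connected radial set has at most one hole, so the condition $0<\Om<1/2$ is
necessary by \cite[Theorem~A]{GPSY21}. Sufficiency and (i) follow from
Theorem~\ref{thm:pattern}, applied to a disk with $N$ holes.

\medskip
\noindent\emph{Proof of \textup{(ii)}.}
Start from the solution with $k=2$ in Proposition~\ref{prop:seed}. Insert the
second and third holes at its two distinguished centers. Insert each of the
remaining $N-3$ holes at the outer center produced by the preceding step. If
the parameters are successively small enough, the $N$ holes have pairwise
different areas, and the centroids of the first three are not collinear. An
isometry preserving the patch maps each hole to itself. It then fixes three
noncollinear points, so it is the identity.

\medskip
\noindent\emph{Proof of \textup{(iii)}.}
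We construct nondegenerate solutions $z^n\in\cO_{n+1}$, $n\ge1$, such that
$D_n=D(z^n)$ is connected and has $n$ holes, together with admissible centers
$x_n\in D_n$. Proposition~\ref{prop:seed} gives $z^1$ and $x_1$. Put $B_0=\C$
and $\eta_0=1$.

Suppose that $z^n$ and $x_n$ are given, and that $x_n$ and the $n$-th hole lie
in the interior of $B_{n-1}$. Choose a closed disk $B_n\subset B_{n-1}\cap D_n$
centered at $x_n$, of radius at most $2^{-n}$. Then choose
$0<\eta_n\le\eta_{n-1}/2$ such that every $z$ with $\|z-z^n\|\le\eta_n$ has the
following properties:
\begin{itemize}
\item $z\in\cO_{n+1}$, with the same enclosure order as $z^n$;
\item $B_n\subset D(z)$, and the $n$-th hole of $D(z)$ lies in $B_{n-1}$;
\item $|\nabla\Psi_{z^n}|>\eta_n$ on $\Gamma(z)$.
\end{itemize}
Insert a curve at $x_n$. Let $z^{n+1}$ be the new solution and $x_{n+1}$ its
outer center. Take $\eps$ so small that $x_{n+1}$ and the new hole lie in the
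interior of $B_n$, that the old curves move by at most $\eta_n/2$ in $X$, and
that
\[
 \|\nabla\Psi_{z^{n+1}}-\nabla\Psi_{z^n}\|_{L^\infty(\R^2)}\le\eta_n/2 .
\]
The last requirement can be met because
\begin{equation}\label{eq:sup}
 \|\nabla\psi_A-\nabla\psi_{A'}\|_{L^\infty}
 \le C|A\mathbin\triangle A'|^{1/2}
\end{equation}
for all bounded measurable sets $A,A'$.

Each curve converges in $X$ as $n\to\infty$. Let $\widetilde z^{\,n}$ be the
configuration of the first $n+1$ limit curves. Then
$\|\widetilde z^{\,n}-z^n\|\le\sum_{l\ge n}\eta_l/2\le\eta_n$, so
$\widetilde z^{\,n}$ has the three properties above. The limit curves therefore
bound Jordan domains $G,H_1,H_2,\dots$. The sets $\overline{H_j}\subset G$ are
pairwise disjoint, and $\overline{H_j}\subset B_{j-1}\setminus B_j$. With
$\{x_\infty\}=\bigcap_nB_n$, the set
\[
 D=G\setminus\Bigl(\{x_\infty\}\cup\bigcup_{j\ge1}\overline{H_j}\Bigr)
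 =\bigcup_{n\ge1}\bigl(D(\widetilde z^{\,n})\setminus B_n\bigr)
\]
is an increasing union of connected open sets. Hence it is open and connected.

For $n\ge l$, all holes of $D_n$ and of $D$ after the $l$-th lie in $B_l$. It
follows that $\limsup_n|D_n\mathbin\triangle D|\le|B_l|$ for every $l$. Thus
$|D_n\mathbin\triangle D|\to0$, and $\nabla\Psi_{z^n}-\nabla\Psi_D\to0$
uniformly by \eqref{eq:sup}. Passing to the limit in \eqref{eq:weak} shows that
$D$ is a $V$-state with angular velocity $\Om$.

By the same convergence, $\Psi_D$ is constant on each limit curve. Its gradient
does not vanish there, because
$\|\nabla\Psi_D-\nabla\Psi_{z^n}\|_{L^\infty}\le\eta_n$. Near
$\Gamma(\widetilde z^{\,n})$, the difference
$\Psi_D-\Psi_{\widetilde z^{\,n}}$ is harmonic. The proof of
Lemma~\ref{lem:KNS} therefore applies, and every limit curve is analytic.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:half}]
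Let $\cK$ be the set in Lemma~\ref{lem:countable}(ii).

(i) For $\Om=\mu/2$ and $\gamma=0$ one has $\cF=-\cG$ on $\cO_1$ and
$\Psi_{p_0}=-\Phi$. Also, $\ell_{p_0}(\cos2\theta)=2\pi q\ne0$. By
Lemmas~\ref{lem:ellipse} and~\ref{lem:linellipse}, the Kirchhoff ellipse $p_0$
is a nondegenerate solution. Its unbounded region contains the center
$y_{\rm out}$, whose type $\Tout(\mu,0)$ is weakly admissible. Inserting a curve
there adds a simply connected component and leaves a weakly admissible center in
the unbounded region. After $N-1$ insertions we obtain the required $V$-state.

(ii) For $\Om=(1-\mu)/2$, apply case (b) of Proposition~\ref{prop:insert}. It
produces a nondegenerate solution with one hole and a weakly admissible center
in the patch. The hole and the center are as close to the origin as we please,
and the outer curve is as close in $X$ to the unit circle as we please. Insert
$N-1$ further holes, each at the outer center produced by the preceding step,
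with successively small parameters.

In both cases the boundary is analytic by Lemma~\ref{lem:KNS}.
\end{proof}

\begin{remark}
The proof of (i) reduces the question left open in Remark~\ref{rem:scope} to
the existence of one suitable solution. At a given $\Om$, it suffices to find a
nondegenerate solution with at most two components, no holes, and a weakly
admissible center in its unbounded region. The disk does not qualify, because
its exterior stagnation points form a circle.
\end{remark}

\appendix

\section{An implicit function theorem with a right inverse}

\begin{lemma}\label{lem:IFT}
Let $Z_1,Z_2$ be Banach spaces, and let $F$ be an analytic map from a
neighborhood of $(0,u_0)\in\R\times Z_1$ to $Z_2$. Suppose that $F(0,u_0)=0$
and that $D_uF(0,u_0)$ has a bounded right inverse. Then there is an analytic
curve $u(t)$, defined for small $|t|$, such that $u(0)=u_0$, $F(t,u(t))=0$, and
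$D_uF(t,u(t))$ has a bounded right inverse.
\end{lemma}

\begin{proof}
Let $S$ be the given right inverse. The map $(t,f)\mapsto F(t,u_0+Sf)$ is
analytic near $(0,0)\in\R\times Z_2$, and its derivative in $f$ at that point is
the identity. The analytic implicit-function theorem gives a curve of zeros
$f(t)$ with $f(0)=0$. Put $u(t)=u_0+Sf(t)$. For small $|t|$ the operator
$J_t=D_uF(t,u(t))S$ is close to the identity, and $SJ_t^{-1}$ is the required
right inverse.
\end{proof}

\end{document}
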